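\documentclass[aps,prb,onecolumn,amsmath,amssymb,nofootinbib]{revtex4-2}
\usepackage{amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Absence of logarithmic corrections in the strongly disordered antiferromagnetic spin-1/2 Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the spin-$1/2$ Heisenberg antiferromagnetic chain with independent, power-law distributed couplings. For every disorder strength above a finite threshold, we prove that the magnitude of the mean ground-state correlation at distance $r$ lies between two constant multiples of $r^{-2}$. Likewise, that of the mean end-to-end correlation of $L$ spins lies between two constant multiples of $L^{-1}$. The same bounds hold for all positive moments. In this regime, the logarithmic factor suggested by quantum Monte Carlo data, and not seen by Wada and Hoyos in chains of $100$ spins, is therefore absent at all distances. We also prove that the logarithm of a typical correlation is of order $-\sqrt r$. The proof does not assume the strong-disorder renormalization group. It uses the loop representation of the ground state to construct a Brownian potential which governs the interacting chain, with controlled errors on every scale.
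\end{abstract}

\maketitle

\section{Introduction}

Most of what is known about infinite-randomness criticality in interacting systems comes from the strong-disorder renormalization group (SDRG)~\cite{MDH,Fisher} and from simulations. The standard example is the random Heisenberg antiferromagnet
\begin{equation}
H=\sum_{i=1}^{L-1}J_i\,\mathbf S_i\cdot\mathbf S_{i+1},\qquad
P_D(J)=D^{-1}J^{1/D-1}\quad(0<J<1).
\end{equation}
Here $L$ is even, the spins are $1/2$, and the $J_i$ are independent with density $P_D$. We write $C_{x,y}=\langle\mathbf S_x\cdot\mathbf S_y\rangle$ for the ground-state correlation and an overline for the disorder average. The SDRG predicts $\overline{C_{x,x+r}}\sim(-1)^rr^{-2}$ and, typically, $-\ln|C_{x,x+r}|\sim\sqrt r$~\cite{Fisher}. It also predicts $\overline{C_{1,L}}\sim-1/L$~\cite{FY}.

The first prediction is disputed. Shu \emph{et al.}~\cite{Shu} found that their quantum Monte Carlo data carry an extra factor $(\ln r)^{\sigma_s}$, with $\sigma_s$ between about $0.3$ and $0.7$. No such factor appears in the subleading terms of the SDRG~\cite{Juhasz}, and finite-size effects can imitate one in the XX chain~\cite{GH}. Wada and Hoyos~\cite{WH} applied an adaptive density-matrix renormalization group to $100$ spins with $D$ up to about $3$. They saw no logarithm, but noted that one could set in at larger sizes. Simulations cannot close this gap. Neither can calculations within the SDRG, since the suspected effect is one that the SDRG neglects.

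To our knowledge, no rigorous result determines even the exponent. Aizenman and Nachtergaele~\cite{AN} introduced the loop representation used below and derived a dichotomy between dimerization and slow decay. Anomaly arguments suggest slow decay in random chains without giving its rate~\cite{Panahi}. Parts of Fisher's picture have been proved for free particles~\cite{KV} and for the classical random-field Ising chain~\cite{CGH}, where $2\times2$ transfer matrices are available. Here we prove the following.

\begin{theorem}
There is $D_0<\infty$ with the following property. For $D\ge D_0$ and $s>0$ there are constants $0<c<C<\infty$ such that, for all even $L$,
\begin{align}
c\,r^{-2}&\le\overline{|C_{x,x+r}|^s}\le C\,r^{-2}\qquad(1\le r<x\le L-2r),\label{bulk}\\
c\,L^{-1}&\le\overline{|C_{1,L}|^s}\le C\,L^{-1}.\label{ends}
\end{align}
Moreover, for every $\eta>0$ there is $M$ such that
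\begin{equation}
\Pr\left(M^{-1}\sqrt r\le-\ln|C_{x,x+r}|\le M\sqrt r\right)\ge1-\eta\label{typ}
\end{equation}
whenever $r\ge M$ and both spins are at least $Mr$ sites from the ends.
\end{theorem}

The sign of $C_{x,x+r}$ is $(-1)^r$ in every sample, so $s=1$ gives the mean correlations. The bounds are uniform in $L$ and hence hold in any thermodynamic limit.

The main obstacle is that each SDRG step changes the logarithm of a coupling by an uncontrolled amount of order one. Over a distance $r$ there are of order $r$ steps, while the signal is only $\sqrt r$. We overcome this by redefining the renormalized couplings on every scale through exact crossing probabilities. The corrections then have mean zero by symmetry, and only renormalize the variance of a Brownian potential.

Section~\ref{method} sets up the loop representation and two deterministic tools. Section~\ref{results} constructs the potential and proves the theorem. Section~\ref{conc} discusses what remains open.

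\section{Disorder description and method}\label{method}

\subsection{Loop representation}

We multiply all couplings by $e^{-D}$, which leaves the ground state unchanged. Then $\zeta_i=-\ln J_i$ is $D$ times one plus a unit exponential variable. We extend this sequence to all $i\in\mathbb Z$. The letters $c,C$ denote positive constants which may change from line to line.

Colour the space-time strip $[i,i+1]\times\mathbb R$ black for odd $i$ and white for even $i$. A \emph{rung} at $(i,t)$ is a thin channel of the opposite colour, which cuts strip $i$ and joins its two neighbours. The interfaces between the colours form loops. Take Poisson rungs of intensities $J_i/2$, weighted by $2^{\#\text{loops}}$, with white exterior. Let the time extent tend to infinity and call the resulting law $P$. Then~\cite{AN}
\begin{equation}
C_{x,y}=\tfrac34(-1)^{x-y}P(x\sim y),
\end{equation}
where $x\sim y$ means that $(x,0)$ and $(y,0)$ lie on the same loop. This happens exactly when the two points border the same black cluster and the same white cluster.

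Each colour forms a random-cluster model with $q=4$. We use its standard properties~\cite{AN,Grimmett}:
\begin{itemize}
\item Events increasing in the same colour are positively correlated (FKG).
\item Given the exterior of a region, the law inside lies stochastically between those with white and with black wired boundary.
\item The conditional intensity of rungs on strip $i$ lies in $[J_i/4,J_i]$.
\item A rectangle has a horizontal crossing of one colour exactly when it has no vertical crossing of the other.
\end{itemize}
Exploration arguments are understood on the Trotter lattice, with the mesh then sent to zero.

A bound holds \emph{in a box} if it holds for every boundary condition on that box. Such bounds can be applied successively in disjoint boxes, as for independent trials.

\subsection{Potentials}

As in the SDRG~\cite{LMF}, we encode the couplings in a potential. For a continuous function $U$ and an interval $I$, define the \emph{rise} and the \emph{fall}
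\[
R(I)=\max_{u\le v\in I}[U(v)-U(u)],\qquad F(I)=\max_{u\le v\in I}[U(u)-U(v)],
\]
and write $\osc U=\max U-\min U$.

We say that $U$ \emph{describes} an interval $\Lambda$ with \emph{accuracy} $E\ge1$ if the following hold for every integer interval $I=[x,y]\subset\Lambda$ and every $T\ge e^{F(I)+E}$.
\begin{enumerate}
\item[(V)] The rectangle $I\times[-T,T]$ lacks a black vertical crossing with probability at most $Te^{E-R(I)}$, in the box $I\times[-2T,2T]$.
\item[(H)] The box $I\times[0,T]$ has a black horizontal crossing with probability at least $1/2$.
\item[(A)] In the box $I\times[-T,T]$, if the first strip is black, a black path joins $(x,0)$ to the right side with probability at least $p_1=e^{\min_IU-U(x)-E}$. If the last strip is black, one joins $(y,0)$ to the left side with probability at least $p_2=e^{U(y)-\max_IU-E}$.
\end{enumerate}
We require the same statements with the colours exchanged and $U$ replaced by $-U$. Replacing $U$ by $U'$ worsens the accuracy by at most $\osc_\Lambda(U-U')$.

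Two consequences are used repeatedly. First, if both end strips of $I$ are black, then in the box of (A)
\begin{equation}
P\big((x,0)\text{ and }(y,0)\text{ are joined in black}\big)\ge p_1^2p_2/4.\label{point}
\end{equation}
Indeed, by time reflection, paths from $(x,0)$ ending above and below $(y,0)$ each have probability at least $p_1/2$. A path from $(y,0)$ to the left side must meet one of them, and FKG gives \eqref{point}.

Second, let $I\subset I'$ and $R(I)\ge F(I')+w$, and put $T=e^{F(I')+w/2}$. A \emph{black frame} for $(I,I')$ consists of a black vertical crossing of $I\times[-T,T]$ and black horizontal crossings of $I'\times[0,T]$ and $I'\times[-T,0]$. By (V) and repeated use of (H),
\begin{equation}
P(\text{no frame})\le Ce^{E-w/2}.\label{frame}
\end{equation}
White frames are defined symmetrically.

\subsection{Decimation of a network}

Our first tool is a one-sided version of the SDRG. A \emph{network} in an interval $I$ consists of \emph{posts} $j=1,\dots,n$, with a \emph{bridge} from each post to the next. Post $j$ has a time unit $\tau_j\ge1$, a height $h_j\ge3+\ln\tau_j$, and a random set $Z_j\subset\mathbb R$ of \emph{breaks}, which is decreasing in black. Bridge $j$ is a family of black-increasing events $B_j(s)$ and has a height $g_j$. Breaks and bridges are covariant under time translations. The \emph{slab of radius} $T$ is $I\times[-T,T]$. We assume:
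\begin{enumerate}
\item[(N1)] The event $B_j(0)$ has probability at least $e^{u_j-g_j}$ in the slab of radius $e^{u_j}$, for some $u_j$ with $e^{u_j}\ge10\max(\tau_j,\tau_{j+1})$.
\item[(N2)] There is $\kappa\ge1$, with $\kappa(\tau_j+\tau_{j+1})\le e^{g_j}$ for all $j$, such that the following holds. Choose a set $S$ of posts and, for each, a time interval of length $\tau_j$. In any slab containing the $5\tau_j$-neighbourhoods of these intervals, the probability that each interval meets its $Z_j$ is at most $\kappa^k\prod_{j\in S}\tau_je^{-h_j}$. Here $k$ counts the pairs $j,j+1\in S$ whose neighbourhoods overlap.
\end{enumerate}
The network defines a planar graph, made of the lines $\{j\}\times(\mathbb R\setminus Z_j)$ and a horizontal edge wherever $B_j(s)$ occurs. We may add \emph{end posts} $0$ and $n+1$, which have no breaks and infinite height.

Let $R_*$ and $F_*$ be the largest alternating sums of consecutive finite heights of the forms $h-g+\dots+h$ and $g-h+\dots+g$, respectively (zero if there are none). Let $\Theta$ be $n+2$ plus the sum of all finite heights.

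\begin{lemma}\label{net}
Put $e_*=C(n+1)\ln\Theta+\max_j\ln\tau_j$ and let $T\ge e^{F_*+e_*}$.
\begin{enumerate}
\item[(i)] In the slab of radius $2T$, the graph has no vertical crossing of $[-T,T]$ with probability at most $Te^{e_*-R_*}$.
\item[(ii)] In the slab of radius $T$, the end posts are joined with probability at least $3/4$.
\item[(iii)] If bridge $0$ may be used only at time $0$, they are joined in that slab with probability at least $e^{-g_0-\delta-e_*}$, where $\delta=\max_{0\le k\le n}\sum_{j=1}^k(g_j-h_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Q=C\Theta^2$, and let $b$ be a large multiple of $\ln Q$. We maintain an alternating list of \emph{blocks} of consecutive posts and of \emph{links} between them. At each step we eliminate an element of smallest height $m$. The level $m$ starts at $0$ and never decreases. Initially the links are the bridges, and the blocks are single posts of height $h_j-3$.

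\emph{Invariant for links.} A link of height $g$ last modified at level $t$ has a parameter $u\in[t,g]$, no smaller than any $u_j$ in the hull of its two blocks. That hull is crossed horizontally during $[-e^t,e^t]$ with probability at least $e^{u-g}$, in the slab of radius $3e^u$. By repeated trials, for $t\le m\le g$ it is crossed during $[-e^m,e^m]$ with probability at least
\begin{equation}
c\,e^{\max(m,u)-g},\label{link}
\end{equation}
in the slab of radius $3e^{\max(m,u)}$.

\emph{Invariants for blocks.} A block of finite height $h$ has two properties.
\begin{enumerate}
\item[(a)] For $s\le h$, it is crossed vertically during $[-e^s,e^s]$ with probability at least $1/2$. This holds in the slab of radius $3e^{\max(s,u)}$, for the $u$ of either adjacent link.
\item[(b)] It contains posts $j_1<\dots<j_k$, and there are lengths $l_i\ge\max(e^{g_{j_i}},\tau_{j_{i+1}})$, with
\[
\prod_{i\le k}e^{-h_{j_i}}\prod_{i<k}(Cl_i)\le e^{-h-3}.
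\]
Outside an exceptional event, the lack of a vertical crossing during a time interval $\mathcal T$ forces breaks $s_i\in Z_{j_i}$ with $|s_{i+1}-s_i|\le l_i$, all within $2(k-1)Qe^m$ of $\mathcal T$.
\end{enumerate}
Single posts have both properties by (N2).

To use (b), sum (N2) over grid intervals containing $s_1,\dots,s_k$. Step $i$ contributes at most $C[l_i+\kappa(\tau_{j_i}+\tau_{j_i+1})]\le Cl_i$. Hence
\begin{equation}
P(\text{no crossing, no exception})\le\big(|\mathcal T|+4(k-1)Qe^m+2\tau_{j_1}\big)e^{-h-3}.\label{cert}
\end{equation}

\emph{Eliminating a block.} Suppose its links have heights $g,g'$. Intersect their two crossing events with a vertical crossing of the block. By \eqref{link}, (a) and FKG, we obtain a link of height $g+g'-m+C$ and parameter $\max(m,u,u')$.

\emph{Eliminating a link.} Merge its two blocks, of heights $h,h'$. The same gluing extends each outer link across the merged block and raises its height by $C$.

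Divide time into windows of length $Qe^m$. By \eqref{link}, each window contains a horizontal crossing of the merged block except with probability $e^{-cQ}$. We call a failure exceptional. All relevant times are at most $e^{\Theta+C(n+1)b}$, so exceptions have total probability at most $e^{-cQ}$, which is negligible.

If every two consecutive windows are crossed vertically in one of the old blocks, the horizontal crossings glue these paths together. So the merged block can fail only if both old blocks fail in the same double window. Concatenating their lists, with the new length $l=2nQe^m$, gives (b) with height $h+h'-m-b$.

Give the merged block the height $\max(h,h',h+h'-m-b)$ and the corresponding list. Property (a) is inherited for $s\le\max(h,h')$. Larger $s$ occur only if $h,h'\ge m+b$, and then (a) follows from \eqref{cert}. A block containing an end post keeps infinite height.

\emph{Conclusion.} A step raises the largest sum $g-h+\dots+g$ by at most $Cb$. The same is true of the largest such sum beginning with the first link. In particular, all levels are at most $F_*+C(n+1)b$.

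For (ii), continue until one link remains, and then repeat trials.

For (iii), first raise $u_0$ and $g_0$ by the same amount, so that $u_0$ exceeds all these levels and all other $u_j$. The first link is then never eliminated as the smallest element, and \eqref{link} never requires a second trial of it. When it is the only link left, its probability $e^{u-g}$ obeys the stated bound.

For (i), keep only the posts which realize $R_*$. If the smallest element is an outermost block, discard it together with its link. No step lowers the total alternating sum by more than $Cb$. Apply \eqref{cert} to the last block.
\end{proof}

As a first application, take the black strips as posts, with their rungs as breaks, $h=\zeta$ and $\tau=\kappa=1$. A bridge occurs at $s$ if, during $[s,s+1]$, the white strip has a rung and its black neighbours in $I$ have none. Its height is $\zeta+O(1)$. The end posts represent the sides of $I$, and are attached by a sure bridge if the end strip is black.

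Let $U_0$ have slope $\zeta_i$ on black strips and $-\zeta_i$ on white ones. Lemma~\ref{net} shows that $U_0$ describes any $\Lambda$ with accuracy
\begin{equation}
C|\Lambda|\ln\Big(|\Lambda|+\sum_{\Lambda}\zeta_i\Big).\label{bare}
\end{equation}

\subsection{The exact height of a renormalized bond}

The error \eqref{bare} is extensive. Our second tool removes such errors.

Let $U$ increase on black strips and decrease on white ones. A \emph{piece} is an interval on which $U$ takes its two extreme values at the endpoints. It is black if $U$ ascends and white otherwise. Its height is $\Delta=\max(R,F)$, and its largest countermove is $f=\min(R,F)$.

Consider adjacent pieces $I_j$ of alternating colours, and put $H_j=I_{j-1}\cup I_j\cup I_{j+1}$. Let $E$ exceed a large absolute constant. Assume that $U$ describes each $H_j$ with accuracy $E$, and that
\begin{equation}
f_i+40E\le\Delta_j\le E^2\qquad(|i-j|\le3).\label{margin}
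\end{equation}
Set $\tau_j=\exp[20E+\max(f_{j-1},f_j,f_{j+1})]$. For a black piece, define $h_j$ by
\begin{equation}
\tau_je^{-h_j}=P\big(\text{white crosses }H_j\times[-2\tau_j,2\tau_j]\text{ horizontally}\big),\label{height}
\end{equation}
evaluated in $H_j\times[-4\tau_j,4\tau_j]$ with white wired boundary. For a white piece, exchange the colours.

\begin{lemma}\label{match}
We have $|h_j-\Delta_j|\le2E$. There is a network whose posts are the black pieces, with heights $h_j$, and whose bridges are the white pieces, with heights $h_j+O(1)$. Its connections give actual black connections in $\bigcup H_j$, except on an event of probability at most $\exp(-e^E)$ per post and unit time. The same holds with the colours exchanged.
\end{lemma}

The point is that one number $h_j$ serves both colours, with an error $O(1)$ rather than $O(E)$.

\begin{proof}
\emph{Cuts.} Let $I_j=[x,y]$ be black. A \emph{cut} at time $s$ consists of three paths:
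\begin{itemize}
\item a white path in $I_{j-1}$ from the left side of $H_j$ to $(x,s)$;
\item a black path in $I_j$ from $(x,s)$ to $(y,s)$;
\item a white path in $I_{j+1}$ from $(y,s)$ to the right side.
\end{itemize}
All three must stay within time $\tau_je^{-19E}$ of $s$. They occupy disjoint boxes. By (A) and \eqref{point}, a cut has probability at least $e^{-5E}/4$ under any exterior condition. A time window of length $\tau_j/2$ therefore contains a cut except with probability much smaller than $\exp(-e^E)$.

Every black vertical crossing of $H_j$ through that window meets the black part of the cut. All such crossings are thus connected to each other.

\emph{Loss of memory.} Keep the two vertical sides in \eqref{height} wired together in white, but change the top and bottom conditions. We claim that the probability changes by at most $2\exp(-e^E)$.

Couple the two measures edge by edge with a reference configuration. The latter is sampled independently in the three boxes of a trial cut, each with the boundary condition least favourable to its path. By monotonicity, both configurations can be made to contain the reference edges of the relevant colour in each box.

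Explore from below for the lowest reference path in each box. This reveals only edges on or below that path. If a path is missing, reveal the rest of that trial and go on to the next. Do likewise from above. Once a cut is found on each side of the central rectangle, the two measures have identical boundary conditions between the cuts. This proves the claim.

\emph{Posts.} Let $s\in Z_j$ if white crosses $H_j\times[s-\tau_j,s+\tau_j]$ horizontally. At unbroken times there are black vertical crossings, and the cuts connect successive ones.

By (V), white crosses the narrower rectangle $I_j\times[-2\tau_j,2\tau_j]$ with probability at most $2\tau_je^{E-\Delta_j}$. This gives $h_j\ge\Delta_j-2E$.

Conversely, $R(H_j)=\Delta_j$. By (H), white crosses $H_j$ within the time $T=e^{\Delta_j+E}$ with probability at least $1/2$. This requires a break or a missing cut, so $(T+\tau_j)e^{-h_j}\ge1/4$. Hence $h_j\le\Delta_j+2E$.

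For (N2), use the box of \eqref{height} around each chosen interval. Only boxes of consecutive posts can overlap. When they do, replace both by the narrower boxes based on the pieces themselves. Each replacement costs a factor at most $2e^{3E}$. The boxes are now disjoint, so (N2) holds with $\kappa=4e^{6E}$. The required bounds on $\kappa$ and $\tau_j$ follow from \eqref{margin}.

\emph{Bridges.} Now let $I_j$ be white, and put $\tau'=4\max(\tau_{j-1},\tau_j,\tau_{j+1})$. Let $B(s)$ be the event that one black cluster of $H_j\times[s-\tau',s+\tau']$ contains vertical crossings of both $I_{j-1}$ and $I_{j+1}$. Through the cuts, it connects the two posts if they are unbroken at $s$.

By (V), both vertical crossings exist with probability at least $1/2$. Condition on the leftmost one in $I_{j-1}$, the rightmost one in $I_{j+1}$, and everything outside the region between them. The law in that region is at least as black as that of the full rectangle with each side wired in black and with white top and bottom. Wiring the two sides together changes probabilities by at most a factor $4$.

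Divide the rectangle into boxes of duration $8\tau_j$. By loss of memory, each contains a black horizontal crossing with conditional probability at least $\tau_je^{-h_j}/2$. Thus $P(B(s))\ge c\tau'e^{-h_j}$, which is (N1) with $e^u=3\tau'$.
\end{proof}

\section{Analytical results}\label{results}

\subsection{The renormalized potential}

Fix $p=10^4$, and let $\|\cdot\|_p$ be the $L^p$ norm over the disorder.

\begin{lemma}\label{pot}
For $D\ge D_0$ there are a random potential $U$ and a number $\sigma>0$ such that every interval of length $n$ has the following properties.
\begin{enumerate}
\item[(i)] It is described by $U$ with an accuracy $E$ obeying $\|E\|_p\le Cn^{0.49}$.
\item[(ii)] Its couplings can be realized jointly with a Brownian motion $W$ of variance $\sigma^2$ per unit length, independently of all other couplings, so that $\|\osc(U-W)\|_p\le Cn^{0.49}$.
\end{enumerate}
\end{lemma}

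\begin{proof}
We use a multiscale induction which tolerates a bounded number of bad regions, as is customary for percolation in random environments~\cite{Klein}. Let $\ell_{k+1}=\ell_k^{5/4}$. During the induction, constants depend on neither $D$ nor $\ell_0$. We first choose $\ell_0$ large, and then $D_0$. Integer parts are suppressed.

We construct potentials $U_k$ such that the accuracy $E_k$ on any interval of length at most $\ell_k$ obeys
\begin{equation}
\|E_k\|_p\le D\ell_k^{0.39}.\label{ind}
\end{equation}
For $k=0$, this follows from \eqref{bare} when $D$ is large. This is the only essential use of strong disorder.

The increments of $U_{k+1}-U_k$ will have three properties. They are bounded by $2D\ell_k^{-0.53}$. They depend only on couplings within distance $12\ell_k^{0.95}$. Finally, translating the couplings by one site translates them and reverses their sign.

By the last property, the sum of two successive increments has mean zero. The moment inequalities for finitely dependent sums then give, on $n$ sites and for every fixed $q$,
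\begin{equation}
\|\osc(U_{k+1}-U_k)\|_q\le C_qD\ell_k^{-0.05}\sqrt n,\qquad
\|\osc U_k\|_q\le C_qD\sqrt n.\label{mom}
\end{equation}
The total correction on a strip is below $D/2$. Every $U_k$ thus increases on black strips and decreases on white ones.

\emph{Step 1: good sites.} Write
\[
\ell=\ell_k,\qquad\lambda=\ell^{0.95},\qquad K=D\ell^{0.47},\qquad\bar E=D\ell^{0.4}.
\]
A $\Gamma$-minimum is a point from which $U_k$ climbs by $\Gamma$ on both sides before going lower, with ties broken to the left. The $\Gamma$-maxima are defined likewise~\cite{NP}. These extrema alternate and delimit pieces with $f\le\Gamma\le\Delta$. Their set shrinks as $\Gamma$ grows.

An \emph{anchor} is a $K$-extremum whose three nearest $K$-pieces on each side have heights at least $2K$. Call a site $z$ \emph{good} if the following hold on $[z-10\lambda,z+10\lambda]$:
\begin{enumerate}
\item[(G1)] $U_k$ describes this window with accuracy $\bar E$.
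\item[(G2)] $U_k$ varies by less than $K$ over any distance $\ell^{0.93}$.
\item[(G3)] Every subinterval of length $\lambda$ contains an anchor which can be recognized from $U_k$ on that subinterval.
\end{enumerate}
Conditions (G1) and (G2) fail with probability at most $\ell^{-4}$, by \eqref{ind} and \eqref{mom}.

For (G3), take $\ell^{0.94}$ consecutive sites. By Donsker's theorem for $U_0/D$ and by \eqref{mom}, there is a probability at least $c$ that $U_k$ stays within $K/10$ of a sawtooth with eight slopes of height $3K$. This produces an anchor. A length $\lambda$ offers $c\ell^{0.01}$ independent trials.

Thus a site is bad with probability at most $\ell^{-3}$. Sites $30\lambda$ apart are good or bad independently.

\emph{Step 2: the new potential.} Near a good site, two successive anchors enclose at most $2\ell^{0.02}$ $K$-extrema. Put $w=40\bar E$, so that $K/w=\ell^{0.07}/40$. By the pigeonhole principle there is a least $\Gamma\in\{K,K+w,\dots\}$, with $\Gamma+w\le2K$, for which the $\Gamma$- and $(\Gamma+w)$-extrema between these anchors coincide. Use them to divide that stretch into pieces.

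Condition \eqref{margin}, with $E=\bar E$, then holds within a stretch. Its upper bound follows from (G2). It also holds across anchors. Indeed, the two pieces on either side of an anchor have $f\le K$ and $\Delta\ge2K$, while all pieces have $f\le2K-w$ and $\Delta\ge K+w$.

On each piece with a good left endpoint, add a constant to the slope of $U_k$ so that the absolute increment over the piece becomes the exact height \eqref{height}. Leave all other slopes unchanged. This defines $U_{k+1}$. The correction per site is at most $2\bar E/\ell^{0.93}$, by Lemma~\ref{match} and (G2). The construction is local and treats both colours alike, so the three announced properties hold.

\emph{Step 3: its accuracy.} Let $|\Lambda|\le\ell_{k+1}$. Define
\[
A=K+\max\,(E_k+\osc U_k+\osc U_{k+1}),
\]
where the maximum is over subintervals of $\Lambda$ of length at most $\lambda$. By \eqref{ind} and \eqref{mom}, $\|A\|_p\le CD\ell^{0.476}$.

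By \eqref{bare}, every $U_k$ also has an accuracy on $n$ sites whose $L^q$ norm is at most $C_qDn^2$. Put $N=6p$. Except with probability $2\ell^{-N}$, we therefore have $A\le D\ell^3$, and the bad sites of $\Lambda$ are covered by $N$ intervals of length $60\lambda$. Assume both.

Fix $I\subset\Lambda$. Take as posts the black pieces in $I$ which are at distance at least $5\lambda$ from the covering intervals and from the ends of $I$. There are at most $\ell^{0.32}$ of them. Lemma~\ref{match} supplies all bridges except at most $N+2$, whose total span is $O(N\lambda)$.

Each missing bridge is supplied by joining the left endpoints of its two posts at equal times. This uses \eqref{point} in $O(N)$ successive windows. To attach such an endpoint to its post, use (A) across the piece and a vertical crossing of the piece. An end bridge is built in the same way, starting from the side of $I$. A white end strip costs one more rung, of probability at least $ce^{-2A}$. By FKG, all these bridges satisfy (N1), with $u=4A$ and $g\le CNA$.

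Apart from these gaps, the heights of the network agree up to $O(1)$ with the increments of $U_{k+1}$ over the pieces. Hence $R_*$, $F_*$ and $\delta$ differ by at most $CNA$ from the corresponding quantities in (V), (H) and (A). Also $e_*\le CA$. The exceptions in Lemma~\ref{match} are negligible, since $\Theta\le CND\ell^5\ll e^{\bar E}$.

Lemma~\ref{net}, applied in both directions and to both colours, now gives $E_{k+1}\le CNA$. On the discarded event we use the crude bound and the Cauchy--Schwarz inequality. Altogether,
\[
\|E_{k+1}\|_p\le CND\ell^{0.476}+CD\ell^{5/2-N/(2p)}\le D\ell^{0.48}\le D\ell_{k+1}^{0.39}.
\]
This closes the induction.

\emph{Step 4: the limit.} From now on constants may depend on $D$. Let $U=\lim U_k$, with all potentials vanishing at $0$. For $\ell_{k-1}<n\le\ell_k$, Eqs.~\eqref{ind} and \eqref{mom} give $\|E\|_p\le Cn^{0.4875}$. This proves (i).

Let $\sigma_k^2$ be the asymptotic variance of $U_k$ per site. By \eqref{mom}, $\sigma_k=\sigma+O(\ell_k^{-0.05})$ for some $\sigma\ge D/2$.

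For (ii), choose $k$ with $\ell_{k-1}\le n^{1/4}<\ell_k$. Replacing $U$ by $U_k$, and $\sigma$ by $\sigma_k$, costs $O(n^{0.4875})$ in $L^p$. Divide the interval into blocks of a common even length of order $\sqrt n$, and trim $O(n^{1/4})$ sites from the ends of each. The remaining block increments are independent, identically distributed and centred, and each depends only on the couplings in its own block. Their standard deviation differs from the asymptotic value by $O(n^{1/8})$.

The trimmed terms and the oscillations within blocks contribute $O(n^{3/8})$. Finally, the Skorokhod embedding~\cite{MP} couples $m$ normalized independent summands with bounded moments to a Brownian motion, with maximal error $O(m^{1/3})$ in $L^p$. Here this contributes $O(n^{5/12})$, which proves (ii).
\end{proof}

\subsection{Mean correlations: upper bounds}

Take a given spin as the origin. Apply Lemma~\ref{pot}(ii) independently in the dyadic shells on both sides of it, and concatenate the results to a two-sided Brownian motion with $W(0)=0$.

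Put $a=1/200$ and $\epsilon=a/10$. Call a dyadic length $d$ \emph{regular} if:
\begin{enumerate}
\item[(R1)] $W$ describes $[-d,d]$ with accuracy $d^{1/2-a}$.
\item[(R2)] $|W(u)-W(v)|\le d^\epsilon(1+|u-v|)^{1/2}$ on $[-d,d]$.
\item[(R3)] $\rho_*(d)\ge d^{1/2-\epsilon}$, where $\rho_*(d)=\min(\osc_{[-d,0]}W,\osc_{[0,d]}W)$.
\end{enumerate}
Regularity depends only on the couplings and on $W$ within $[-d,d]$. By Lemma~\ref{pot},
\begin{equation}
\Pr(d\text{ is irregular})\le Cd^{-50}.\label{irr}
\end{equation}

Follow $W$ to the right, or to the left, until its oscillation reaches $\rho$. Let $M_+(\rho)$ and $M_-(\rho)$ be the maxima seen so far, and put $X=M_--M_+$. The next lemma shows that a loop can be long only if the two sides nearly balance.

\begin{lemma}\label{conf}
Let $W$ describe $[-d,d]$ with accuracy $E$, and let $|X(\rho)|\ge b\ge8w$ for some $\rho\le\rho_*(d)$. Suppose that $W$ varies by at most $b/4$ over any distance $3dw/b$, and by at most $w/10$ over unit distances. Then the loop through $(0,0)$ reaches $\pm d$ with probability at most $Cd\,e^{E-w/4}$.
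\end{lemma}

\begin{proof}
By colour symmetry, assume $X\ge b$. Let $x<0$ be the position of the left maximum, and $y>0$ that of the right minimum. Since the two oscillations are equal,
\[
W\le W(x)-b\ \text{ on }[0,y],\qquad W\ge W(y)+b\ \text{ on }[x,0].
\]
For $0\le j\le b/(2w)$, let $x_j$ be the last point before $0$ where $W=W(x)-jw$. Some interval $[x_j,x_{j+1}]$ has length at most $3dw/b$. Put $x'=x_j$.

For $0\le z\le y$, the fall of $[x',z]$ is at least $W(x')-\min_{[x',z]}W\ge b/2$. A rise ending before $x_{j+1}$ is at most $b/4$. A rise ending later ends at a level at most $W(x')-w$. Thus
\[
F([x',z])\ge R([x',z])+w\qquad(0\le z\le y).
\]
The mirror argument gives $y'\in(0,y]$ with the same inequality on $[z,y']$ for $x\le z\le0$.

Round $x'$ and $y'$ to integers, and use \eqref{frame} with margin $w/2$. Except with the stated probability, there are white frames for all pairs $([x',z-1],[x',z])$ with $0<z\le y'$, and for their mirror counterparts.

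Follow the loop from the origin until it first reaches $x'$ or $y'$, say $x'$. Let $z-1$ be its rightmost position until then. The horizontal crossings of $[x',z]$ confine this arc to the time window of that frame. The arc must then intersect the white vertical crossing of $[x',z-1]$, which is impossible for an interface.
\end{proof}

Take $b=d^{1/2-a/4}$ and $w=10d^{1/2-a}$. Call $d$ \emph{confining} if it is regular and $|X(\rho)|\ge b$ for some $\rho\le\rho_*(d)$. For $d$ above a constant $d_0$, Lemma~\ref{conf} then bounds the probability of reaching $\pm d$ by $e^{-d^{1/3}}$.

If the origin is the left end of the chain, we use only the right side and set $M_-(\rho)=\rho$. The same conclusion follows from the single white frame on $[0,y']$.

\begin{lemma}\label{brown}
Condition on $W$ in $[-d,d]$, where $d_0\le d\le n/2$, and put $\rho_0=\max(\sqrt d,\osc_{[-d,d]}W)$. The event
\begin{equation}
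|X(\rho)|\le2\rho^{1-a/4}\quad\text{for all }\rho\in[\rho_0,\rho_*(n)]\label{bal}
\end{equation}
has probability at most $C\rho_0^2/n$ in the bulk, and at most $C\rho_0/\sqrt n$ at an end.
\end{lemma}

\begin{proof}
We parametrize Brownian motion by its range, as in Ref.~\cite{Imhof}. On reaching oscillation $\rho$, it is at its maximum or at its minimum. By gambler's ruin, it reaches oscillation $\rho'$ without renewing the opposite extremum with probability $\rho/\rho'$.

Thus the two derivatives $M_\pm'\in\{0,1\}$ flip independently, at rate $1$ in the variable $v=\ln\rho$. The indicator of their disagreement flips at rate $2$, and $X'$ is constantly $1$ or $-1$ during each disagreement.

Under \eqref{bal}, a disagreement starting at $v$ lasts at most $Ce^{-av/4}$. A history with $k$ flips on $[v_0,v_1]$ has density $2^ke^{-2(v_1-v_0)}$. Summing over histories which have only such short disagreements up to $\rho=e^{v_1}$ gives at most
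\begin{equation}
Ce^{-2(v_1-v_0)}\exp\Big(C\int_0^\infty e^{-av/4}dv\Big)\le C(\rho_0/\rho)^2.\label{flip}
\end{equation}

It remains to convert oscillation into distance. Put $\rho_i=2^i\rho_0$. Suppose $\rho_*(n)\in[\rho_k,\rho_{k+1})$ with $\rho_k\le\sqrt n$, where smaller values are included in the case $k=0$. On one side, and for some $i\le k$, the passage from $\rho_i$ to $\rho_{i+1}$ then takes a distance at least $2^{i-k}n/4$. For $i=0$ we measure this passage from distance $d$.

Given the past, such a slow passage has probability at most $C\exp(-c2^{k-i}n/\rho_k^2)$. Apply \eqref{flip} before and after it, and sum over $i$. This case has probability at most $C4^{-k}\exp(-cn/\rho_k^2)$.

The sum over $k$ is $O(\rho_0^2/n)$. By \eqref{flip}, so is the contribution of $\rho_*(n)\ge\sqrt n$. At an end the flip rate is $1$ instead of $2$, which gives the second bound.
\end{proof}

Let $n$ be dyadic. Let $\theta$ be the least value of $e^{-d^{1/3}}$ over confining $d\in[d_0,n]$, or $1$ if there is none. Decompose according to the largest $d\le n$ which is confining or irregular, taking $d=d_0$ if there is none.

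All larger scales are then regular and not confining, and this implies \eqref{bal}. To see it, take the first dyadic $d'>d$ with $\rho_*(d')\ge\rho$. By (R3), $d'\le2\rho^{1/(1/2-\epsilon)}$, and therefore $|X(\rho)|<(d')^{1/2-a/4}\le2\rho^{1-a/4}$.

The increments of $W$ outside $[-d,d]$ are independent of all data inside. Lemma~\ref{brown}, whose bound is trivial for $d=n$, gives
\[
\overline{\theta^s}\le\frac Cn\sum_d\overline{\rho_0^2\big(e^{-sd^{1/3}}+\mathbf 1_{d\text{ irregular}}+\mathbf 1_{d=d_0}\big)}\le\frac{C_s}n\qquad(s>0).
\]
The last step uses \eqref{irr} and $\overline{\rho_0^4}\le Cd^2$. At an end, the bound is $C_s/\sqrt n$.

For two spins $x,y$ at distance $r$, choose $r/4<n\le r/2$. Then $\theta_x$ and $\theta_y$ are independent, and
\[
P(x\sim y)\le\min(\theta_x,\theta_y)\le\sqrt{\theta_x\theta_y}.
\]
This proves the upper bounds in \eqref{bulk} and \eqref{ends}.

\subsection{Mean correlations: lower bounds}

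We build a long singlet from four surviving walks, following the picture of Refs.~\cite{Fisher,IR}.

\begin{lemma}\label{arm}
Let $[-1,0]$ be a black strip, fix $\alpha\ge10$, and let $n$ be large and dyadic. There is an event of probability at least $c/\sqrt n$, determined by the data in $[-1,n]$, on which:
\begin{enumerate}
\item[(i)] $\zeta_{-1}\le C$, $\ \alpha\sqrt n\le W(n)\le(\alpha+1)\sqrt n$, and $F([0,n])\le\sqrt n$;
\item[(ii)] a black path in $[-1,n]\times\mathbb R$ joins $(-1,0)$ to position $n$ with probability at least $0.99$.
\end{enumerate}
\end{lemma}

\begin{proof}
Weight the disorder on $[0,n]$ by $(1+W(n))\mathbf 1\{W>-1\text{ on }[0,n]\}$. Then $1+W$ is a three-dimensional Bessel process. The conditions on $W$ in (i) have weighted probability at least some $c_0>0$.

By the martingale property, \eqref{irr} and the Cauchy--Schwarz inequality, the one-sided conditions (R1) and (R2) fail at scale $d$ with weighted probability $O(d^{-24})$. By the Dvoretzky--Erd\H os test~\cite{MP}, the Bessel process eventually stays above $1+z^{1/2-\epsilon}$.

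Choose a large constant $d_1$. With weighted probability at least $c_0/2$, the conditions on $W$ hold, all scales in $[d_1,n]$ obey (R1) and (R2), and $W(z)\ge z^{1/2-\epsilon}$ on $[d_1,n]$. The unweighted probability of this event is at least $c/\sqrt n$.

Let $z\le n$ be large. A fall in $[0,z]$ which ends before $z^{1-8\epsilon}$ has size $O(z^{1/2-3\epsilon})$, whereas $R([0,z])\ge z^{1/2-\epsilon}$. A fall ending later is at most $R([0,z])-z^{1/2-5\epsilon}$.

Since $5\epsilon<a$, the bounds \eqref{frame} are summable over $z$. For a large constant $d_2$, black frames for all pairs $([0,z-1],[0,z])$ with $d_2\le z\le n$ thus exist with probability at least $0.995$.

By (R2), the duration of the frame at $d_2$ is bounded by a constant. Require $\zeta_{-1}\in[Z,Z+1]$ with $Z$ a large constant. With probability at least $0.995$, the strip $[-1,0]$ is then uncut throughout that duration.

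On these events, the black cluster of $(-1,0)$ contains the frame at $d_2$. Suppose it reaches $z-1$ but not $z$, for some $d_2<z\le n$. It cannot meet the horizontal crossings of frame $z$, so it stays between them. It therefore meets the vertical crossing of that frame, which connects it to them. This is a contradiction.
\end{proof}

Let $y=x+r$, with $r$ large and odd. By colour symmetry, we may take the strips $[x,x+1]$ and $[y-1,y]$ to be black. Choose a dyadic $n\in(r/8,r/4]$.

Apply Lemma~\ref{arm}, or its reflected and colour-reversed versions, four times. We use two black arms pointing inward from $x$ and $y$, with $\alpha=10$, and two white arms pointing outward, with $\alpha=100$. In the remaining middle interval, require $\osc W\le\sqrt n$.

These five events are independent, so their intersection has probability at least $c/r^2$. We discard an event of probability $O(r^{-50})$, so that (R1) and (R2) hold at scale $r$ on the whole region.

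The fall of $[x,y]$ is now at most $4\sqrt n$, while each inner arm rises by at least $10\sqrt n$. The rise of the whole region is at most $30\sqrt n$, while each outer arm falls by at least $100\sqrt n$.

Apply \eqref{frame} with $w=\sqrt n$. With probability $1-o(1)$, black horizontal crossings of $[x,y]$, above and below time zero, join vertical crossings of the two inner intervals. Each inner arm must meet this connected set. In the same way, a white set spanning the whole region connects the two outer arms. Hence $P(x\sim y)\ge1/2$, which proves the lower bound in \eqref{bulk} for large odd $r$.

For the remaining $r$ we use
\begin{equation}
P(x\sim y+1)\ge cJ_y\,P(x\sim y)^2.\label{ins}
\end{equation}
To prove it, put $t=P(x\sim y)/6$. With probability at least $3t$, we have $x\sim y$ and the strips $y-1,y,y+1$ have no rung during $(0,t)$. If $y+1$ lies on a different loop, inserting a rung on strip $y$ in this interval merges the two loops. The insertion is injective and has total weight $J_yt/4$, which gives \eqref{ins}.

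On our event $J_y\ge c$, so \eqref{ins} covers large even $r$. Iterating it from $P(x\sim x)=1$ covers bounded distances.

The two end spins border the same white cluster automatically. Only the two inner arms are needed, at a cost $c/L$. This completes the proof of \eqref{ends}.

\subsection{Typical correlations}

Take a dyadic $n\in(r/4,r/2]$. The variable $n^{-1/2}\max_{\rho\le\rho_*(n)}|X(\rho)|$ is almost surely positive, and its law does not depend on $n$. Apply Lemma~\ref{conf} with $b=\delta\sqrt r$ and $w=\delta'\sqrt r$, choosing first $\delta$ and then $\delta'$ small. By Brownian scaling and continuity, its hypotheses hold with probability close to one. This gives the first inequality in \eqref{typ}.

For the second, Eq.~\eqref{ins} allows us to assume that $r$ is odd. Put $y=x+r$, with colours as above. Choose constants $M_1,M_2,M_3$ successively large. By Lemma~\ref{pot}, the following hold with probability close to one:
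\begin{itemize}
\item The oscillation of $U$ on $[x-1,y+1]$ is at most $M_1\sqrt r/2$.
\item Within distance $M_2r$ on each side of $[x,y]$, there is an interval $I_\pm$ with fall at least $2M_1\sqrt r$ and rise at most $M_1\sqrt r/2$.
\item On the whole region, the oscillation is at most $M_3\sqrt r$ and the accuracy is $o(\sqrt r)$.
\end{itemize}
Put $T=e^{M_1\sqrt r}$. By \eqref{point}, the points $(x,0)$ and $(y,0)$ are joined in black within $[x,y]\times[-T,T]$ with probability at least $e^{-CM_3\sqrt r}$.

We now join them in white outside this box. Use \eqref{point} to connect $(x,0)$ and $(x,3T)$, each at equal times, to the near endpoint of $I_-$. Use (A) to continue both paths across $I_-$ within time $T$. They then meet a white vertical crossing of $I_-\times[-4T,4T]$, which (V) provides. Do the same to the right of $y$. Finally, join $(x-1,3T)$ to $(y+1,3T)$ during $[2T,4T]$.

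By FKG, these white events have conditional probability at least $e^{-CM_3\sqrt r}$. Together with the black connection they imply $x\sim y$. This proves \eqref{typ} and completes the proof of the theorem.

\section{Conclusions and discussion}\label{conc}

For all sufficiently strong but finite disorder, we have established the bulk exponent $2$, the end-to-end exponent $1$ and the typical-correlation exponent $1/2$ of the random Heisenberg chain. The mean correlations are determined up to constant factors. In this regime, the conclusion that Ref.~\cite{WH} drew from finite chains therefore holds at all lengths. A factor $(\ln r)^{\sigma_s}$ with $\sigma_s\ne0$ cannot be a universal property of the random-singlet phase. Since all positive moments have the same exponent, these correlations show no multiscaling either.

Equation~\eqref{flip} shows why no logarithm arises. A spin can escape decimation through a near-resonance, an effect which the SDRG omits. At logarithmic energy scale $\rho$, however, the relative weight of such events is bounded by a negative power of $\rho$. Their sum over scales converges, so they change only the amplitude.

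Our result has two limitations. First, we have not computed $D_0$, and the proof would give a value far above those simulated in Refs.~\cite{Shu,WH}. Carrying the conclusion down to those values still requires the usual assumption that every $D>0$ flows to the same fixed point. Second, we have not shown that $r^2\overline{C_{x,x+r}}$ converges along even and along odd $r$, or that the distribution in \eqref{typ} has a limit. The amplitude relation of Ref.~\cite{Hoyos} and the universal distribution proposed in Ref.~\cite{WH} are therefore not proved here.

\begin{thebibliography}{99}
\bibitem{MDH} S.-k. Ma, C. Dasgupta, and C.-k. Hu, Phys. Rev. Lett. \textbf{43}, 1434 (1979).
\bibitem{Fisher} D. S. Fisher, Phys. Rev. B \textbf{50}, 3799 (1994).
\bibitem{FY} D. S. Fisher and A. P. Young, Phys. Rev. B \textbf{58}, 9131 (1998).
\bibitem{Shu} Y.-R. Shu, D.-X. Yao, C.-W. Ke, Y.-C. Lin, and A. W. Sandvik, Phys. Rev. B \textbf{94}, 174442 (2016).
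\bibitem{Juhasz} R. Juh\'asz, arXiv:2105.13139.
\bibitem{GH} J. C. Getelina and J. A. Hoyos, arXiv:1910.00631.
\bibitem{WH} A. H. O. Wada and J. A. Hoyos, Phys. Rev. B \textbf{105}, 104205 (2022).
\bibitem{AN} M. Aizenman and B. Nachtergaele, Commun. Math. Phys. \textbf{164}, 17 (1994).
\bibitem{Panahi} Y. Panahi, S. Sahu, N. Manjunath, and C. Wang, arXiv:2602.02648.
\bibitem{KV} M. Kotowski and B. Vir\'ag, Commun. Math. Phys. \textbf{352}, 905 (2017).
\bibitem{CGH} O. Collin, G. Giacomin, and Y. Hu, arXiv:2305.12413 and arXiv:2401.03927.
\bibitem{Grimmett} G. Grimmett, \emph{The Random-Cluster Model} (Springer, Berlin, 2006).
\bibitem{LMF} P. Le Doussal, C. Monthus, and D. S. Fisher, Phys. Rev. E \textbf{59}, 4795 (1999).
\bibitem{Klein} A. Klein, Ann. Probab. \textbf{22}, 1227 (1994).
\bibitem{NP} J. Neveu and J. Pitman, in \emph{S\'eminaire de Probabilit\'es XXIII}, Lecture Notes in Mathematics Vol.~1372 (Springer, Berlin, 1989), p.~239.
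\bibitem{MP} P. M\"orters and Y. Peres, \emph{Brownian Motion} (Cambridge University Press, Cambridge, 2010).
\bibitem{Imhof} J.-P. Imhof, Ann. Probab. \textbf{13}, 1011 (1985).
\bibitem{IR} F. Igl\'oi and H. Rieger, Phys. Rev. B \textbf{57}, 11404 (1998).
\bibitem{Hoyos} J. A. Hoyos, A. P. Vieira, N. Laflorencie, and E. Miranda, Phys. Rev. B \textbf{76}, 174425 (2007).
\end{thebibliography}

\end{document}
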